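\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bN}{\beta_{\mathrm N}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathfrak e}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}
\newcommand{\sB}{\mathsf b}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\title[The critical curve of the planar antiferromagnet]{The critical curve of the planar antiferromagnetic Ising model in a weak external field}
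\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the phase diagram of the Ising antiferromagnet on $\Z^2$ at all temperatures when the uniform field $h$ is weak. There is an analytic function $\bN$ such that the Gibbs state is unique if and only if $\beta\le\bN(h)$. Correlations decay exponentially for $\beta<\bN(h)$, the order parameter vanishes continuously at $\bN(h)$, and the pressure has Onsager's logarithmic singularity there. Results of Dobrushin (1968) and of Jiang and Lang (2026) gave regions of nonuniqueness, but left open whether there is a single transition.
\end{abstract}

\maketitle

\section{Introduction and main result}

Fix $\beta\ge0$, $h\in\R$, a finite set $\Lambda\subset\Z^2$ and $\eta\in\{\pm1\}^{\Z^2}$. The antiferromagnetic Ising measure in $\Lambda$ gives each configuration $\sigma$ that equals $\eta$ outside $\Lambda$ the probability
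\begin{equation}\label{eq:model}
\mu^\eta_{\Lambda,\beta,h}[\sigma]\propto\exp\Big[-\beta\sum_{uv\cap\Lambda\ne\emptyset}\sigma_u\sigma_v+h\sum_{u\in\Lambda}\sigma_u\Big],
\end{equation}
where $uv$ runs over nearest-neighbor edges. At $h=0$ the critical point is $\beta_c=\frac12\log(1+\sqrt2)$.

Let $B_n=[-n,n]^2\cap\Z^2$ and $|u|=|u_1|+|u_2|$. We write $\mathrm N\pm$ for the N\'eel boundary conditions $\eta_u=\pm(-1)^{|u|}$. The order parameter is
\[
\mm(\beta,h):=\inf_{n\ge1}\Big(\mu^{\mathrm N+}_{B_n,\beta,h}[\sigma_0=+1]-\mu^{\mathrm N-}_{B_n,\beta,h}[\sigma_0=+1]\Big).
\]
It vanishes exactly when the Gibbs state is unique.

\begin{theorem}\label{thm:main}
There exist $h_0,c>0$ and an even real-analytic function $\bN$ on $(-h_0,h_0)$, with $\bN(0)=\beta_c$, such that the following holds for every $|h|<h_0$.
\begin{enumerate}
\item[(i)] If $0\le\beta\le\bN(h)$, there is exactly one Gibbs state. In this state,
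\[|\Cov(\sigma_0,\sigma_{ne_1})|\le e^{-c(\bN(h)-\beta)n},\qquad\forall n\ge1.\]
\item[(ii)] If $\beta>\bN(h)$, then $\mm(\beta,h)>0$, so the Gibbs state is not unique.
\end{enumerate}
\end{theorem}

Since $\mm$ is an infimum of continuous functions, (i) implies that $\mm(\beta,h)\to0$ as $\beta\downarrow\bN(h)$. In case (ii) there are exactly two extremal states, by \cite{GH00}. Our second theorem identifies the singularity of the pressure $p(\beta,h)$ on the critical curve.

\begin{theorem}\label{thm:pressure}
There is an even real-analytic function $\kappa>0$ on $(-h_0,h_0)$, with $\kappa(0)=1$, such that for each $|h|<h_0$ and some polynomial $P_h$ of degree at most two,
\[
p(\bN(h)+t,h)=p(\beta_c+\kappa(h)t,0)+P_h(t)+O(|t|^{9/4})\qquad\text{as }t\to0.
\]
\end{theorem}

By Onsager's formula \cite{Ons44}, the leading nonanalytic term is thus $\frac4\pi\kappa(h)^2t^2\log(1/|t|)$.

Dobrushin \cite{Dob68} proved nonuniqueness for large $\beta$ and small $|h|$. Jiang and Lang \cite{JL26} recently proved it in every dimension $d\ge2$, for every $\beta$ above the zero-field critical point and all $|h|$ below a nonquantitative threshold depending on $\beta$. In the other direction, the inequality of Ding, Song and Sun \cite{DSS23} gives uniqueness for $\beta\le\beta_c$, so that $\bN(h)\ge\beta_c$. The curve separating the two regimes appears as a conjecture in \cite[Figure~1]{JL26}.

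This curve has long been studied in the physics literature; see \cite{Fis60} for a solvable decorated model, \cite{Kau87} for the weak-field prediction and \cite{BW90} for numerics. We know of no field $h\ne0$ for which its existence had been proved. The obstacle is the lack of monotonicity in $\beta$ or $h$. Griffiths' inequalities do not apply, and related monotonicity statements are false on general graphs \cite{BHW99,DSS23}.

Our results should also be compared with universality theorems for small perturbations of the planar Ising model. Energy correlations were treated in \cite{GGM12,AGG23}, and critical spin correlations in the recent preprint \cite{OAI26a}. These works require the perturbation to be even in the spins, whereas the field in \eqref{eq:model} is odd. Moreover, constructing one critical point does not by itself determine the Gibbs states on either side of it.

We renormalize the model by replacing local terms of the interaction with their conditional expectations under the critical zero-field measure. This scheme, and a decay estimate of exponent three for even symmetric functions, appear in \cite{OAI26a}. We give a different proof of that estimate, with a logarithmic loss, and use no result of \cite{OAI26a}. The main new step is a passage from transfer-matrix bounds on a cylinder to bounds in a box that are uniform in the boundary condition. It shows that the odd terms, whose signs alternate at every scale, are irrelevant. We then follow the flow almost up to the correlation length and conclude with a finite-size criterion. The criterion adapts the doubling argument of \cite{OAI26c}; see \cite{Gro26} for extensions of that argument, including to near-degenerate spectra.

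The proof is two-dimensional and perturbative in $h$. It says nothing about large fields or $d\ge3$, and we do not compute the magnetic exponents or the curvature of $\bN$.

Section~\ref{sec:prelim} collects the external inputs. Section~\ref{sec:linear} estimates conditional expectations at criticality. In Section~\ref{sec:RG} we construct $\bN$ and compare the model near this curve with the zero-field model. Section~\ref{sec:phases} identifies the Gibbs states and completes the proofs.

\section{Preliminaries}\label{sec:prelim}

We write $Z_{M,N}(\beta,h)$ for the antiferromagnetic partition function on the $M\times N$ torus, where $M,N\ge3$ may have either parity. Constants $c,C$ may change from line to line. A function of the spins is \emph{even} or \emph{odd} according to its behavior under the global spin flip.

\subsection{The ferromagnetic formulation}

In the variables $\widehat\sigma_u=(-1)^{|u|}\sigma_u$, the model is a ferromagnet in a staggered field. The usual monotonicity arguments \cite[Chapters~3 and~6]{FV18} give the following facts. The limits $\mu^{\mathrm N\pm}$ of the N\'eel measures exist, are mixing under even translations, and are exchanged by a unit translation. Furthermore,
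\[\mm=\tfrac12\big(\langle\sigma_0\rangle^{\mathrm N+}-\langle\sigma_0\rangle^{\mathrm N-}\big).\]
If $p(\beta,h,\varepsilon)$ is the pressure with the additional term $\varepsilon\sum_u\widehat\sigma_u$ in the exponent, then
\begin{equation}\label{eq:cusp}
p(\beta,h,\varepsilon)-p(\beta,h)\ge\mm(\beta,h)|\varepsilon|.
\end{equation}
We also use the theorem of Georgii and Higuchi \cite{GH00}: every Gibbs state of \eqref{eq:model} is a mixture of $\mu^{\mathrm N+}$ and $\mu^{\mathrm N-}$.

\subsection{The mixing input}

Consider a ferromagnetic Ising model with arbitrary fields on a finite graph. Given disjoint vertex sets $A$ and $B$, let $Z(a,b)$ be the partition function with spins $a$ on $A$ and $b$ on $B$. Set
\[\Delta:=\log\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)}.\]
Let $\theta$ be the probability that $A$ is connected to $B$ in the zero-field FK measure with $A\cup B$ wired. A version of the next lemma appears in \cite[Lemma~2.2]{OAI26b}.

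\begin{lemma}\label{lem:cross}
For all $a,a',b,b'$,
\[\frac{Z(a,b)Z(a',b')}{Z(a,b')Z(a',b)}\le e^{2\Delta}\le(1-\theta)^{-4}.\]
The same bounds hold for the ratio of the laws on $A$ under two conditions on $B$.
\end{lemma}

\begin{proof}
By the FKG lattice condition, $\log[Z(a,b)Z(-,-)/(Z(a,-)Z(-,b))]$ is increasing in $a$ and in $b$. It therefore lies in $[0,\Delta]$, which gives the first inequality.

Contract $A$ to a vertex $o$. Adding a field at $o$ does not change $\Delta$, so we may assume that $\langle\sigma_o\rangle=\pm\tanh(\Delta/4)$ when the spins on $B$ equal $\pm$. By \cite[Theorem~1.1]{DSS23}, the difference between these two expectations is largest when all fields vanish. In that case $Z(+,-)/Z(+,+)=1-\theta$. This proves the second inequality, and the last statement follows by summing over $a'$.
\end{proof}

\begin{lemma}\label{lem:mixing}
The following holds for the zero-field ferromagnet at $\beta_c$, for all integers $K\ge4$ and $R\ge r\ge10$.
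\begin{enumerate}
\item[(i)] Let $I$ be a horizontal segment of length at most $2KR$. The laws on $I$ under two boundary conditions outside its $R$-neighborhood have ratio at most $C_K$.
\item[(ii)] In the rectangle $[-KR,KR]\times(-2R,2R)$, take two boundary conditions that agree on the rows $\pm2R$. The laws on $B_{R+1}$ differ by at most $Ce^{-cK}$ in total variation.
\item[(iii)] The laws on $B_r$ under two boundary conditions outside $B_R$ differ by at most $C(r/R)^c$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem~1]{DHN11}, critical FK-Ising crossing probabilities of rectangles with bounded aspect ratio stay away from $0$ and $1$, uniformly in the boundary condition. Separating dual crossings then give $\theta\le1-c_K$, $\theta\le Ce^{-cK}$ and $\theta\le C(r/R)^c$ in the three cases. In (ii), the spins on the rows $\pm2R$ are treated as fields. Now apply Lemma~\ref{lem:cross}.
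\end{proof}

\subsection{The zero-field partition function}

\begin{lemma}\label{lem:kaufman}
Fix $\beta_1>\beta_c$. There are $c,C>0$ with the following property. Let $\beta\in[0,\beta_1]$, $t=\beta-\beta_c$ and $m\ge4$, and suppose that $\epsilon:=m^3e^{-c|t|m}\le1$. If $M,N\in[m,3m]$ and $M$ is even, then
\[
\big|Z_{M,N}(\beta,0)e^{-p(\beta,0)MN}-q\big|\le C\epsilon,
\]
where $q=1$ if $t<0$, and $q=1+(-1)^N$ if $t>0$.
\end{lemma}

\begin{proof}
In the variables $\widehat\sigma$, the vertical boundary condition is periodic for even $N$ and antiperiodic for odd $N$. Kaufman's formula \cite{Kau49,MW73} reads
\[
Z_{M,N}=\tfrac12\big[Y_{11}+Y_{10}+(-1)^N(Y_{01}+\operatorname{sgn}(t)Y_{00})\big],\qquad Y_{ab}=2^{MN}\prod_kD(k)^{1/2}.
\]
Here $k_1\in\frac{2\pi}M(\Z+\frac a2)$ and $k_2\in\frac{2\pi}N(\Z+\frac b2)$ modulo $2\pi$, and
\[D(k)=(\sinh2\beta-1)^2+\sinh2\beta\,(2-\cos k_1-\cos k_2).\]
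For $|\operatorname{Im}k_i|\le c|t|$ we have $\operatorname{Re}D\ge c't^2$. Since $\epsilon\le1$ forces $|t|m\ge1$, the function $\log D$ is analytic and bounded by $Cm$ there. Poisson summation gives $\log Y_{ab}=MNp(\beta,0)+O(\epsilon)$ for all $a,b$.
\end{proof}

\section{Conditional expectations at criticality}\label{sec:linear}

In this section the model is the zero-field ferromagnet at $\beta_c$, and $\langle\cdot\rangle$ is its Gibbs state. We take all functions to be real; the estimates extend to complex functions by linearity. Let $\Pi_R$ be the conditional expectation given the spins outside $B_R$, and put
\[\|g\|_R:=\|\Pi_Rg\|_\infty.\]
A renormalization step adds up about $(R/r)^2$ functions of range $r$. We therefore need $\|g\|_R$ to decay faster than $(r/R)^2$.

\subsection{From a cylinder to a box}

Let $T$ be the symmetric row-to-row transfer matrix of the strip $\{-n,\dots,n\}\times\Z$ with free sides. It is positive definite and has positive entries. Suppose that $g$ depends on the spins in $B_r$. For $R\ge r$, let $K_g^R$ be the kernel between the rows $-R$ and $R$ with $g$ inserted, so that $K_1^R=T^{2R}$. Define
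\[
[g]_R^2:=\limsup_{n\to\infty}\frac{\Tr\big(K^R_g(K^R_g)^*\big)}{\Tr T^{4R}}.
\]
On the cylinder $\{-n,\dots,n\}\times(\Z/4R\Z)$, this ratio is the second moment of $K^R_g/K^R_1$, the conditional expectation of $g$ given the rows $\pm R$. In particular, $[g]_R\le\|g\|_\infty$.

\begin{lemma}\label{lem:transfer}
Let $0\le s\le3$, $A\ge4$ and $r\ge10$. If $g$ depends on the spins in $B_r$ and $[g]_R\le M(r/R)^s$ for all $R>r$, then
\[\|g\|_R\le C_A\big(M(r/R)^s+\|g\|_\infty(r/R)^A\big),\qquad\forall R\ge r.\]
\end{lemma}

\begin{proof}
Let $F$ be the conditional expectation of $g$ given the spins outside the rectangle in Lemma~\ref{lem:mixing}(ii). Let $F^+$ be the same function with the spins at the two ends set to $+1$. It depends only on the spins on two segments $I_\pm$ in the rows $\pm2R$. Since we may first replace $g$ by $\Pi_Rg$,
\[|F-F^+|\le\epsilon:=Ce^{-cK}\|g\|_R\qquad\text{pointwise}.\]
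On the cylinder of circumference $8R$, the conditional expectation of $g$ given the rows $\pm2R$ is an average of $F$ over the end spins. Its absolute value is thus at least $(|F^+|-\epsilon)_+$. Hence the cylinder mean of $(|F^+|-\epsilon)_+$ is at most $[g]_{2R}+o(1)$ as $n\to\infty$.

The $R$-neighborhoods of $I_+$ and $I_-$ are disjoint and nonadjacent, both in the cylinder and in $B_{4KR}$. Condition on their complement and apply Lemma~\ref{lem:mixing}(i) to each. This shows that the law on $I_+\cup I_-$, under any boundary condition outside $B_{4KR}$, is at most $C_K^2$ times its law on the cylinder. As $|F|\le2\epsilon+(|F^+|-\epsilon)_+$, we obtain
\[\|g\|_{4KR}\le C_K^2[g]_{2R}+2Ce^{-cK}\|g\|_R.\]
The last term carries no factor $C_K$. Choose $K$ with $2Ce^{-cK}\le(4K)^{-A}$, iterate from $R=r$, and use that $\|g\|_R$ is nonincreasing in $R$.
\end{proof}

\subsection{Alternating sums}

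Write $F_x$ for the translate of $F$ by $x$.

\begin{lemma}\label{lem:odd}
Let $v$ be the law of a sum of $j$ independent uniform variables on $\{-w,\dots,w\}$. Let $F$ depend on the spins in $B_r$, let $\ell\ge1$, and set $g=\sum_yv(y)(-1)^yF_{y\ell e_2}$. Then
\[[g]_R\le2(2w+1)^{-j}\|F\|_\infty,\qquad\forall R>r+jw\ell.\]
\end{lemma}

\begin{proof}
Work in an orthonormal eigenbasis of $T$. Translating $F$ by $y\ell e_2$ multiplies each entry of $K_F^R$ by $e^{yx}$, where $x$ is $\ell$ times the logarithm of a ratio of two eigenvalues. In particular $x$ is real, so $|\sum_{y=-w}^w(-1)^ye^{yx}|\le e^{w|x|}$. Therefore
\[\Big|\sum_yv(y)(-1)^ye^{yx}\Big|\le(2w+1)^{-j}\max\big(e^{jwx},e^{-jwx}\big).\]
Each entry of $K_g^R$ is thus bounded by $(2w+1)^{-j}$ times the larger of the corresponding entries for $F_{\pm jw\ell e_2}$. Sum the squares of the entries.
\end{proof}

\subsection{Even functions}

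Let $\ee_h$ be the average of $\sigma_u\sigma_v-\langle\sigma_u\sigma_v\rangle$ over the two horizontal edges at the origin. Define $\ee_v$ likewise with the vertical edges, and put $\ee=(\ee_h+\ee_v)/2$. A function is \emph{symmetric} if it is invariant under the eight lattice symmetries fixing the origin. For $r\ge10$, write $\bar r=r\log r$.

\begin{proposition}\label{prop:even}
There is a real linear functional $a$ on local functions with the following properties, where $f$ depends on the spins in $B_r$.
\begin{enumerate}
\item[(i)] It vanishes on constants and odd functions, and $a(\sigma_u\sigma_v)=1$ for every edge $uv$. It is invariant under translations and under conditional expectation given the outside of a box. Moreover, $|a(f)|\le C\bar r\|f\|_\infty$.
\item[(ii)] We have $\|\ee\|_R\le C/R$. If $f$ is even and symmetric, then for $A\ge4$ and $R\ge C\bar r$,
\[\|f-\langle f\rangle-a(f)\ee\|_R\le C_A\|f\|_\infty\big((\bar r/R)^3+\bar r^2(\bar r/R)^A\big).\]
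\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be even with $\|f\|_\infty\le1$.

\emph{Step 1: fermions.} We recall the formalism of \cite{SML64}. In terms of Pauli matrices, $T$ is proportional to $V^{1/2}WV^{1/2}$, where $V=\exp(\beta_c\sum_x\mathsf Z_x\mathsf Z_{x+1})$ and $W=\exp(\beta_c\sum_x\mathsf X_x)$. Set
\[\sa_x=\Big(\prod_{y<x}\mathsf X_y\Big)\mathsf Z_x,\qquad\sB_x=\Big(\prod_{y<x}\mathsf X_y\Big)\mathsf Y_x.\]
These are anticommuting self-adjoint involutions, with $\mathsf X_x=i\sa_x\sB_x$ and $\mathsf Z_x\mathsf Z_{x+1}=i\sB_x\sa_{x+1}$. For $u:\Z\to\mathbb C^2$, put $\psi(u)=\sum_x(u_1(x)\sa_x+u_2(x)\sB_x)$. Then $\|\psi(u)\|\le2\|u\|_2$.

We have $T\psi(u)T^{-1}=\psi(\sT u)$ for a positive definite matrix $\sT$ of finite range. Away from the ends of the chain, $\sT$ is a convolution. Its $2\times2$ symbol is the identity at $k=0$, and its eigenvalues at $k\in[-\pi,\pi]$ are $e^{\pm\varepsilon_k}$, where
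\[\cosh\varepsilon_k=2-\cos k,\qquad|k|/2\le\varepsilon_k\le|k|.\]
The state $\omega_N=\Tr(T^N\cdot)/\Tr T^N$ obeys Wick's rule, with
\begin{equation}\label{eq:twopoint}
\omega_N(\psi(u)\psi(u'))=2u'\cdot(1+\sT^{-N})^{-1}u.
\end{equation}
Let $\omega$ be the limit as $N\to\infty$ and then $n\to\infty$. Its two-point function is $2u'\cdot\mathbf 1_{\sT>1}u$.

The operator $O_f:=T^{-R}K_f^RT^{-R}$ does not depend on $R\ge r$. Since $f$ is a polynomial in the edge variables $\sigma_u\sigma_v$, and conjugation by $T$ has finite range, $O_f$ is an even polynomial in the $\sa_x,\sB_x$ with $|x|\le4r$. This polynomial does not depend on $n$ for large $n$. Expand it in Wick monomials with respect to $\omega$:
\[O_f=\sum_{m\text{ even}}\wick{c_m},\qquad\wick{c_m}:=\frac1{m!}\sum_{j_1,\dots,j_m}c_m(j_1,\dots,j_m)\,\wick{\gamma_{j_1}\cdots\gamma_{j_m}}.\]
Here the $\gamma_j$ enumerate the $\sa_x$ and $\sB_x$, the kernels $c_m$ are antisymmetric, and $c_0=\langle f\rangle$.

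\emph{Step 2: bounds on the kernels.} Regard $c_m$ as a multilinear form. Then $\pm2^mc_m(u^1,\dots,u^m)$ is the $\omega$-expectation of the iterated graded commutator of $O_f$ with $\psi(u^1),\dots,\psi(u^m)$. Expand this commutator into $2^m$ terms. In each term write $O_f=T^{-r}K_f^rT^{-r}$, and move the factors $T^{-r}$ outward onto the top eigenvector of $T$. Since $|K_f^r|\le T^{2r}$ entrywise, we have $\|K_f^r\|\le\|T\|^{2r}$. Hence, for finitely supported $u^i$ with Fourier transforms $\tilde u^i$,
\begin{equation}\label{eq:CAR}
|c_m(u^1,\dots,u^m)|\le\prod_{i=1}^m2\big\|e^{r|k|}\tilde u^i\big\|_{L^2(dk/2\pi)}.
\end{equation}

Let $\varpi$ be the convolution, over $1\le j\le\lceil\pi r\rceil$, of the uniform laws on $\{-\lceil5r/j\rceil,\dots,\lceil5r/j\rceil\}$. It is symmetric and supported in $[-C\bar r,C\bar r]$. For $j\le r|k|$, the Fourier transform of the $j$th factor is at most $1/e$ in modulus. Thus $|\tilde\varpi(k)|\le e^{1-r|k|}$.

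Convolve $\varpi$ with the restrictions of $1$, $x$ and $x^2-\operatorname{Var}\varpi$ to a centered interval of length $C\bar r$. For $j=0,1,2$, this gives a function equal to $x^j$ on $[-4r,4r]$ whose weighted norm in \eqref{eq:CAR} is at most $C\bar r^{j+1/2}$. Multiplication by $e^{ikx}$ increases that norm by a factor of at most $e^{r|k|}$. Only the values of $u^i$ on $[-4r,4r]$ affect $c_m$. So the Fourier transform $\tilde c_m(k_1,\dots,k_m)\in(\mathbb C^2)^{\otimes m}$ satisfies
\begin{equation}\label{eq:kernel}
|\partial^j\tilde c_m(k)|\le(C\bar r)^{m/2+j}e^{r\sum_i|k_i|}
\end{equation}
for every partial derivative $\partial^j$ of order $j\le2$.

\emph{Step 3: the cylinder norm.} The formula $[O]_R^2=\lim_n\omega_{4R}(T^{-2R}OT^{2R}O^*)$ defines a seminorm, and $[O_f]_R=[f]_R$. By Wick's rule, $[\wick{c_m}]_R^2$ is $(m!)^{-2}$ times a sum over the $(2m-1)!!\le2^mm!$ pairings of $2m$ fermions. A pair within one monomial is contracted with $\omega_{4R}-\omega$. By \eqref{eq:twopoint}, a pair joining the two monomials is contracted with $2(\sT^{2R}+\sT^{-2R})^{-1}$. Both symbols have norm at most $2e^{-R|k|}$.

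Each pair carries one momentum integral, and $\int e^{-R|k|+2r|k|}dk\le C/R$ for $R\ge4r$. Therefore \eqref{eq:kernel} gives
\begin{equation}\label{eq:wickbound}
[\wick{c_m}]_R\le(C\bar r/R)^{m/2+j},\qquad R\ge C\bar r,
\end{equation}
with $j=0$. By Taylor's theorem, we may take $j\in\{1,2\}$ when $m\le4$ and $\tilde c_m$ vanishes to order $j$ at the origin. Now $\tilde c_4(0)=0$, because it is an alternating $4$-tensor on $\mathbb C^2$. Consequently,
\begin{equation}\label{eq:higher}
\sum_{m\ge4}[\wick{c_m}]_R\le C(\bar r/R)^3,\qquad R\ge C\bar r.
\end{equation}

\emph{Step 4: the quadratic term.} Let $q(x,y)$ be the coefficient of $\wick{i\sa_x\sB_y}$ in $\wick{c_2}$; it is real. Define
\[a(f):=-\sum_{x,y}q(x,y),\qquad b(f):=\sum_{x,y}(y-x)q(x,y),\]
and set $a=0$ on odd functions. By \eqref{eq:kernel}, $|a(f)|\le C\bar r$ and $|b(f)|\le C\bar r^2$. A conditional expectation does not change $K_f^R$ for large $R$, and hence does not change $a$. Horizontal translations clearly preserve $a$. Vertical ones conjugate $O_f$ by powers of $T$, and preserve $a$ because the symbol of $\sT$ at $k=0$ is the identity.

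A vertical edge variable is inserted in $W$ as the factor $\sqrt2-\mathsf X_x$. Also,
\[V^{\pm1/2}\mathsf X_0V^{\mp1/2}=\mathsf X_0\exp\big[\mp\beta_c(\mathsf Z_{-1}\mathsf Z_0+\mathsf Z_0\mathsf Z_1)\big].\]
It follows that
\[
O_{\ee_h}=-\tfrac12\wick{(i\sa_0\sB_{-1}+i\sa_1\sB_0)},\qquad
O_{\ee_v}=-\cosh^2\!\beta_c\,\wick{i\sa_0\sB_0}+\sinh^2\!\beta_c\,\wick{i\sa_1\sB_{-1}}.
\]
Thus $a(\ee_h)=a(\ee_v)=1$, which completes (i). Moreover, $b(\ee_h)=1$ and $b(\ee_v)=-2\sinh^2\beta_c$. The bound $\|\ee\|_R\le C/R$ follows from \eqref{eq:wickbound} and Lemma~\ref{lem:transfer}.

Now let $f$ be symmetric. Choose $\alpha,\alpha'=O(\bar r^2)$ such that $a$ and $b$ both vanish on
\[g:=f-\langle f\rangle-\alpha\ee_h-\alpha'\ee_v.\]
In particular, $\alpha+\alpha'=a(f)$. The function $g$ is invariant under reflection in each axis. Reflection in the horizontal axis transposes $O_g$. This changes the sign of $\wick{\sa_x\sa_y}$ and $\wick{\sB_x\sB_y}$, so these terms are absent. Reflection in the vertical axis acts on even operators by $\sa_x\mapsto\sB_{-x}$ and $\sB_x\mapsto-\sa_{-x}$. Hence the coefficients of $g$ satisfy $q(x,y)=q(-y,-x)$, and $\sum(x+y)q(x,y)=0$.

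All moments of order at most one of the quadratic kernel of $g$ therefore vanish. The second derivatives of its Fourier transform still obey \eqref{eq:kernel}, and the higher kernels of $g$ are those of $f$. By \eqref{eq:wickbound} with $m=j=2$ and by \eqref{eq:higher}, we get $[g]_R\le C(\bar r/R)^3$ for $R\ge C\bar r$.

Since $\|g\|_\infty\le C\bar r^2$, Lemma~\ref{lem:transfer} gives the bound in (ii) for $g$. The same bound holds for the reflection of $g$ in the diagonal. The average of these two functions is $f-\langle f\rangle-a(f)\ee$, which proves (ii).
\end{proof}

\section{Construction of the critical curve}\label{sec:RG}

We return to the antiferromagnetic variables, in which the perturbation is translation invariant. Now $\langle\cdot\rangle$ and $\mu_\T$ denote the zero-field measures at $\beta_c$ on $\Z^2$ and on a torus $\T$. The results of Section~\ref{sec:linear} apply to $\widehat f(\sigma):=f(\widehat\sigma)$. We first define one renormalization step, and then find the temperature at which it can be iterated forever.

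\subsection{One renormalization step}

Let $\ell_0$ be a large power of $3$. Let $L_k$ be the least power of $3$ with $L_k\ge\ell_k^{1/1000}$, and set $\ell_{k+1}=L_k\ell_k$. If $\ell_0$ is large, then $L_k\le L_{k+1}\le L_k^{1.01}$ and $\sum_kL_k^{-1}$ is small. In this subsection we fix $k$ and write $\ell,L,\ell'$ for $\ell_k,L_k,\ell_{k+1}$. Constants do not depend on $\ell$.

An \emph{$\ell$-block} is a set $z+B_{(\ell-1)/2}$ with $z\in\ell\Z^2$. A \emph{polymer} $X$ is a finite connected union of blocks, and $|X|$ is the number of its blocks. A torus is \emph{$\ell$-admissible} if its sides are multiples of $\ell$ and at least $10\ell$. An \emph{interaction} at scale $\ell$, on $\Z^2$ or on such a torus, is a family $U=(U_X)$ in which $U_X$ is a complex function of the spins in $X$. Its norm is
\[\|U\|:=\sup_B\sum_{X\supset B}e^{|X|}\|U_X\|_\infty,\]
where $B$ runs over blocks. On a torus we write $e^U$ for $\exp\sum_XU_X$.

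Put $w=\lfloor L^{1/100}\rfloor$, and let $v$ be as in Lemma~\ref{lem:odd} with $j=500$. For $z\in\ell\Z^2$ and $z'\in\ell'\Z^2$, define
\[
f_z:=\sum_{X\ni z,\ |X|\le w}\frac{U_X}{|X|},\qquad
g_z:=\sum_{y\in\Z^2}v(y_1)v(y_2)\big(f_{z+\ell y}-\langle f_{z+\ell y}\rangle\big),\qquad
G_{z'}:=\sum_zg_z.
\]
The last sum is over the $L^2$ points $z$ in the $\ell'$-block of $z'$. The function $g_z$ depends on the spins in $z+B_r$, where $r:=1002w\ell$. Note that $\bar r\le L^{1/50}\ell$.

Let $Q_{z'}$ be the square of nine $\ell'$-blocks centered at $z'$. Let $\Pi^{z'}$ be the conditional expectation given the spins outside $z'+B_{\ell'}$. Define an interaction $\cA U$ at scale $\ell'$ by $(\cA U)_{Q_{z'}}=\Pi^{z'}G_{z'}$, all other terms being zero.

\begin{lemma}\label{lem:step}
On $\Z^2$ and on each $\ell'$-admissible torus, there is an analytic map $\cR=\cA+\cN$ from the ball $\|U\|\le cL^{-2}$ to interactions at scale $\ell'$, with $\cR0=0$, such that
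\begin{equation}\label{eq:nonlinear}
\|\cN U-\cN\tilde U\|\le\big(CL^4\max(\|U\|,\|\tilde U\|)+\ell^{-20}\big)\|U-\tilde U\|.
\end{equation}
On the torus,
\begin{equation}\label{eq:identity}
\mu_\T[e^U]=e^{\sum_z\langle f_z\rangle}\mu_\T[e^{\cR U}].
\end{equation}
The term $(\cR U)_Y$ is obtained from $(U_X)_{X\subset Y}$ by a rule that does not depend on the torus. The map commutes with complex conjugation, the spin flip and the symmetries of the $\ell'$-blocks.
\end{lemma}

\begin{proof}
We have
\[\sum_XU_X=\sum_z\langle f_z\rangle+\sum_{z'}G_{z'}+\sum_{|X|>w}U_X.\]
Call the terms of the last two sums \emph{atoms}, and denote them by $V_\alpha$. The \emph{support} $Y_\alpha$ of $G_{z'}$ is $Q_{z'}$. That of $U_X$ is the union $\bar X$ of the $\ell'$-blocks meeting $X$. Since $|\bar X|\le4+8|X|/L$, for every $\ell'$-block $B'$,
\begin{equation}\label{eq:large}
\sum_{|X|>w,\ \bar X\supset B'}e^{3|\bar X|}\|U_X\|_\infty\le CL^2e^{-w/2}\|U\|\le\ell^{-20}\|U\|.
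\end{equation}
Hence $\sum_{Y_\alpha\supset B'}e^{3|Y_\alpha|}\|V_\alpha\|_\infty\le CL^2\|U\|$.

Expand $\prod_\alpha e^{V_\alpha}$ as the sum of $\prod_{\alpha\in S}(e^{V_\alpha}-1)$ over sets $S$ of atoms. Split $S$ into components, joining two atoms when their supports overlap. If a component consists of a single atom $G_{z'}$, replace its factor by $\Pi^{z'}(e^{G_{z'}}-1)$. No other factor depends on the spins in $Q_{z'}$, so the $\mu_\T$-expectation is unchanged. The modified sum is
\[\Xi(\sigma)=\sum_{\{Y_i\}\text{ disjoint}}\prod_iJ(Y_i),\]
where $J(Y)$ is the total weight of the components whose supports have union $Y$. Expand $\log\Xi(\sigma)$ in clusters, pointwise in $\sigma$. Let $(\cR U)_Y$ be the sum over the clusters with union $Y$. The same formulas define $\cR$ on $\Z^2$.

Convergence follows from the standard tree bound \cite{KP86}, \cite[Chapter~5]{FV18}. Suppose that weights $x_\alpha\ge0$ satisfy
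\[\delta:=\sup_{B'}\sum_{Y_\alpha\supset B'}x_\alpha e^{(s+1)|Y_\alpha|}\le1.\]
Then the sum of $\prod x_\alpha e^{s|Y_\alpha|}$ over overlap trees rooted at a given block, with the usual symmetry factors, is at most $\delta$. Apply this with $s=2$ to the components, and then with $s=1$ to the clusters. We find that $\cR$ is analytic and bounded by $1$ on a ball of radius $2cL^{-2}$, and that \eqref{eq:identity} holds.

The derivative of $\cR$ at $0$ is $\cA$ plus the map that assigns $U_X$ to $\bar X$ for $|X|>w$. Cauchy's estimate and \eqref{eq:large} give \eqref{eq:nonlinear}. The remaining statements are immediate from the construction.
\end{proof}

Put $R=(\ell'+1)/2$. Then $z+B_R\subset z'+B_{\ell'}$ whenever $z$ lies in the block of $z'$. By Lemma~\ref{lem:mixing}(iii), there is $c_1\in(0,1)$ such that every interaction satisfies
\begin{equation}\label{eq:crude}
\|\cA U\|\le CL^2(r/R)^c\|U\|\le L^{2-c_1}\|U\|.
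\end{equation}

Symmetry gives a much better bound. An element of the space $\mathcal E_k$ consists of an interaction on $\Z^2$ and one on each $\ell_k$-admissible torus, subject to two conditions. First, the interaction on $\Z^2$ is invariant under translations in $\ell_k\Z^2$ and under the lattice symmetries fixing $0$. Second, each torus interaction agrees with it on every polymer that fits in a square of side at most half the shorter side of the torus. With the supremum of the norms, $\mathcal E_k$ is a Banach space. By Lemma~\ref{lem:step}, $\cR$ maps a ball of $\mathcal E_k$ into $\mathcal E_{k+1}$. For $U\in\mathcal E_k$, define
\[E(U):=\ell^{-2}\langle f_0\rangle,\qquad\tau(U):=\ell^{-2}a(\widehat{f_0}).\]
The prefactor in \eqref{eq:identity} is then $e^{E(U)|\T|}$, and $|E(U)|\le\ell^{-2}\|U\|$.

\begin{proposition}\label{prop:step}
Let $U,\tilde U\in\mathcal E_k$ have norms at most $\eta\le L^{-10}$. Put $D=U-\tilde U$ and $D'=\cR U-\cR\tilde U$. Then
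\begin{align}
\ell|\tau(D)|&\le L^{1/10}\|D\|,\label{eq:A}\\
\|D'\|&\le L^{-3/4}\|D\|+C\ell'|\tau(D)|,\label{eq:B}\\
\ell|\tau(D')-\tau(D)|&\le L^5(\eta+\ell^{-10})\|D\|.\label{eq:C}
\end{align}
\end{proposition}

\begin{proof}
Proposition~\ref{prop:even}(i) gives \eqref{eq:A}, for every $D\in\mathcal E_k$. It also gives $\tau(\cA D)=\tau(D)$. Together with \eqref{eq:nonlinear} and \eqref{eq:A} at scale $\ell'$, this proves \eqref{eq:C}.

For \eqref{eq:B}, form $f_z$ and $g_z$ from $D$. Split $\widehat{f_0}=F^e+F^o$ into its even and odd parts. Since $\ell$ is odd, translation invariance becomes
\[\widehat{f_{\ell y}}=F^e_{\ell y}+(-1)^{y_1+y_2}F^o_{\ell y}.\]
The even part $g^e$ of $\widehat{g_0}$ is symmetric and centered, and $a(g^e)=\ell^2\tau(D)$. Proposition~\ref{prop:even}(ii) with $A=10^4$ gives
\[\|g^e\|_R\le CL^{-2.94}\|D\|+C\ell^2|\tau(D)|/R.\]
The odd part $g^o$ has the form in Lemma~\ref{lem:odd}, with $F=\sum_yv(y)(-1)^yF^o_{y\ell e_1}$. That lemma and Lemma~\ref{lem:transfer} give $\|g^o\|_R\le CL^{-5}\|D\|$. Summing the $L^2$ terms of $G_{z'}$, we obtain
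\[\|\cA D\|\le CL^{-0.94}\|D\|+C\ell'|\tau(D)|.\]
Adding \eqref{eq:nonlinear} completes the proof.
\end{proof}

\subsection{Comparison with the zero-field model}

Define $U_0(\beta,h)\in\mathcal E_0$ by assigning each term $-(\beta-\beta_c)\sigma_u\sigma_v$ and $h\sigma_u$ to the union of the blocks that it meets. Then
\[Z_{M,N}(\beta,h)=Z_{M,N}(\beta_c,0)\,\mu_\T[e^{U_0}],\qquad\tau(U_0)=2(\beta-\beta_c).\]
Let $U_{k+1}=\cR U_k$ whenever this is defined, and set
\[\eta_k:=\ell_0^{-1}L_k^{-10},\qquad\rho_k:=\ell_0^{-2}\ell_k^{-1}L_k^{-12},\qquad t_k:=\rho_k/4.\]
We now fix $\ell_0$ large. The constant $C_0$ may depend on $\ell_0$.

\begin{proposition}\label{prop:compare}
There are even real-analytic functions $\bN$ and $\kappa$ on $(-\rho_0,\rho_0)$, with $\bN(0)=\beta_c$, $\kappa(0)=1$ and $3/4\le\kappa\le4/3$, such that the following holds for each $|h|<\rho_0$.
\begin{enumerate}
\item[(i)] For all $k$, $U_k(\bN(h),h)$ is defined and has norm at most $\eta_k$.
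\item[(ii)] There are functions $E_j$, analytic and bounded by $C_0\ell_j^{-7/3}$ in the disc $|t|<t_j$ and real for real $t$, such that
\[
\Big|\frac1{MN}\log\frac{Z_{M,N}(\bN(h)+t,h)}{Z_{M,N}(\beta_c+\kappa(h)t,0)}-\sum_{j<k}E_j(t)\Big|\le C_0\ell_k^{-7/3}
\]
for all $k$, all real $|t|<t_k$ and all $\ell_k$-admissible tori.
\end{enumerate}
\end{proposition}

\begin{proof}
We allow complex $\beta$ and complex $|h|<\rho_0$.

\emph{Step 1: the curve.} We construct analytic functions $\varphi_k(s,h)$, for $|s|<\rho_k$, such that $|2\partial_s\varphi_k-1|\le1/10$ and, at $\beta=\beta_c+\varphi_k(s,h)$,
\begin{equation}\label{eq:domain}
\tau(U_k)=s,\qquad\|U_j\|\le\eta_j\quad\text{and}\quad|\tau(U_j)|<\rho_j\quad\forall j\le k.
\end{equation}
Take $\varphi_0=s/2$. This works because $\|U_0\|\le C\ell_0^2\rho_0\le\eta_0$. Given $\varphi_k$, apply \eqref{eq:B} and \eqref{eq:C} with $\tilde U=0$ to get
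\[\|U_{k+1}\|\le L_k^{-3/4}\eta_k+C\ell_{k+1}\rho_k\le\eta_{k+1},\qquad|\tau(U_{k+1})-s|\le2L_k^{-3}\rho_k.\]
By Rouch\'e's theorem, for $|s'|<\rho_{k+1}$ the equation $\tau(U_{k+1})=s'$ has a unique solution $s=\chi_k(s',h)$ in $|s|<\rho_k/10$. This solution is analytic, and Cauchy's estimate gives $|\partial_{s'}\chi_k-1|\le5L_k^{-3}$. Put $\varphi_{k+1}=\varphi_k(\chi_k,h)$. The derivative bound persists because $\sum_kL_k^{-3}$ is small.

The images of the maps $\varphi_k(\cdot,h)$ are nested and shrink to a point. Define
\[\bN(h):=\beta_c+\lim_k\varphi_k(0,h).\]
This function is analytic. By the symmetries of $\cR$ it is even, and real for real $h$. Also $\bN(0)=\beta_c$, since $\cR0=0$. The image of $\varphi_k(\cdot,h)$ contains the disc of radius $\rho_k/3$ about $\bN(h)-\beta_c$. Hence
\[V_k(t):=U_k(\bN(h)+t,h)\]
is analytic for $|t|<\rho_k/3$ and satisfies the bounds in \eqref{eq:domain}. This proves (i).

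\emph{Step 2: decay on the curve.} Write $x_k=\|V_k(0)\|$ and $s_k=|\tau(V_k(0))|$. Suppose that $\ell_ks_k>L_k^{-2}x_k$ for some $k$. Then \eqref{eq:C} gives $s_{k+1}\ge(1-2L_k^{-3})s_k$, and \eqref{eq:B} gives
\[x_{k+1}\le2L_k^{1/4}\ell_{k+1}s_k<L_{k+1}^2\ell_{k+1}s_{k+1}.\]
So the supposed inequality holds at all later steps, and $s_j$ stays bounded away from zero. This contradicts $s_j<\rho_j$. Therefore $\ell_ks_k\le L_k^{-2}x_k$ for all $k$, and \eqref{eq:B} yields $x_{k+1}\le L_k^{-1/2}x_k$. Thus
\begin{equation}\label{eq:decay}
x_k\le C_0\ell_k^{-1/2},\qquad s_k\le C_0\ell_k^{-3/2}.
\end{equation}

\emph{Step 3: the slope.} Let $\zeta_k(h)=\tau(V_k'(0))$, so that $|2/\zeta_k-1|\le1/10$. Cauchy's estimate gives $\|V_k'(0)\|\le3\eta_k/\rho_k=3\ell_0\ell_kL_k^2$. Apply \eqref{eq:C} to $V_k(t)$ and $V_k(0)$, divide by $t$, and let $t\to0$. By \eqref{eq:decay},
\[|\zeta_{k+1}-\zeta_k|\le C_0L_k^7\ell_k^{-1/2}\le C_0\ell_k^{-0.49}.\]
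So $\zeta_k$ converges uniformly to an analytic function $\zeta$. Set $\kappa(h)=\zeta(h)/\zeta(0)$. Then $9/11\le|\kappa|\le11/9$, and $\kappa$ is even and positive for real $h$.

\emph{Step 4: matching.} For $|t|<t_k$, put
\[D_k(t):=V_k(t)-U_k(\beta_c+\kappa(h)t,0),\qquad\delta_k:=\sup_{|t|<t_k}\|D_k(t)\|.\]
By \eqref{eq:A}, the function $\tau(D_k(t))$ is bounded by $L_k^{1/10}\delta_k/\ell_k$. By Steps 2 and 3, its value at $0$ is $O(\ell_k^{-3/2})$ and its derivative at $0$ is $O(\ell_k^{-0.49})$. Since $t_{k+1}\le t_k/L_k$ and $t_{k+1}\le1/\ell_{k+1}$, Taylor's formula gives
\[\ell_{k+1}|\tau(D_k(t))|\le C_0\ell_k^{-0.49}+2L_k^{-0.9}\delta_k,\qquad|t|<t_{k+1}.\]
By \eqref{eq:B}, $\delta_{k+1}\le L_k^{-1/2}\delta_k+C_0\ell_k^{-0.49}$. It follows that $\delta_k\le C_0\ell_k^{-1/3}$.

Set $E_j(t)=E(D_j(t))$, and apply \eqref{eq:identity} $k$ times to each of the two models. For real parameters the resulting interactions are real, and their sums over polymers differ pointwise by at most $MN\ell_k^{-2}\delta_k$. This proves (ii).
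\end{proof}

\section{The phase diagram}\label{sec:phases}

Proposition~\ref{prop:compare} controls partition functions on tori somewhat larger than the correlation length. In this section we show that this information determines the Gibbs states. The critical curve itself needs a separate argument.

\subsection{A finite-size criterion}

Fix $(\beta,h)$. Let $T_M$ be the transfer matrix of the antiferromagnet on a ring of $M$ sites, chosen symmetric and with positive entries. Order its real eigenvalues as $\lambda_1(M)>|\lambda_2(M)|\ge\cdots$. Then
\begin{equation}\label{eq:modular}
\sum_i\lambda_i(M)^N=Z_{M,N}=Z_{N,M}=\sum_i\lambda_i(N)^M.
\end{equation}

\begin{definition}\label{def:H}
Let $q\in\{1,2\}$ and let $m\ge4$ be even. We say that $\mathrm H_q(m,\delta)$ holds if, for some $p\in\R$, the numbers $z(M,N):=Z_{M,N}e^{-pMN}$ satisfy
\[|z(am,bm)-q|<\delta,\qquad\forall a,b\in\{1,2,3\}.\]
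If $q=2$, we also require an odd $N\in[m,2m]$ with $z(am,N)<\delta$ for all $a\in\{1,2,3\}$.
\end{definition}

For fixed $m$ and $\delta$, this is an open condition on $(\beta,h)$.

\begin{lemma}\label{lem:doubling}
There is an absolute constant $C_*$ such that, for small enough $\delta$, the condition $\mathrm H_q(m,\delta)$ implies $\mathrm H_q(2m,C_*\delta^2)$. It also implies that $\xi:=|\lambda_2(m)/\lambda_1(m)|^m$ satisfies $\xi\le C_*\delta$ if $q=1$, and $1-\xi\le C_*\delta$ if $q=2$.
\end{lemma}

\begin{proof}
For a ring of size $M$, put $y_i=(\lambda_i(M)e^{-pM})^m\ge0$. Suppose that $z(M,bm)=q+O(\delta)$ for $b=1,2,3$. Then $\sum_iy_i=q+O(\delta)$ and $\sum_iy_i(1-y_i)^2=O(\delta)$. Separating the $y_i$ above and below $1/2$, we get
\begin{equation}\label{eq:spectrum}
y_i=1+O(\sqrt\delta)\quad\text{for }i\le q,\qquad\sum_{i\le q}y_i=q+O(\delta),\qquad\sum_{i>q}y_i=O(\delta).
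\end{equation}
This applies to $M=am$ with $a\in\{1,2,3\}$. If $q=2$, the bound on $z(am,N)$ for odd $N$ forces $\lambda_2<0$ and $y_1-y_2=O(\delta)$. In both cases $y_i=1+O(\delta)$ for $i\le q$, which proves the bounds on $\xi$.

It follows that $z(am,bm)=q+O(\delta)$ for all $b\le6$. By \eqref{eq:modular}, \eqref{eq:spectrum} therefore holds also for $M=2am$. For these larger rings, $\sum_{i>q}y_i^2=O(\delta^2)$.

Suppose that $q=2$, and put $N'=2m+1$. The spectrum of the ring $am$ gives $z(am,N')=O(\delta)$. Since $am$ is even, \eqref{eq:modular} expresses $z(am,N')$ as a sum of nonnegative terms, and the sum of their squares is $z(2am,N')$. Hence $z(2am,N')=O(\delta^2)$. For the ring $2am$, this forces $\lambda_2<0$ and $y_1-y_2=O(\delta^2)$.

For both values of $q$ we have now shown that
\[Z_{2am,2bm}=\lambda_1(2am)^{2bm}\big(q+O(\delta^2)\big),\qquad a,b\in\{1,2,3\}.\]
Put $p'=(2m)^{-1}\log\lambda_1(2m)$. The identity $Z_{2am,2m}=Z_{2m,2am}$ gives
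\[\lambda_1(2am)^{2m}=e^{4am^2p'}\big(1+O(\delta^2)\big).\]
Since $p'-p=O(\delta/m^2)$, the condition $\mathrm H_q(2m,C_*\delta^2)$ holds with $p'$ and $N'$.
\end{proof}

\begin{lemma}\label{lem:criterion}
There is an absolute constant $\delta_*>0$ such that the following holds for $\delta\le\delta_*$. Under $\mathrm H_1(m,\delta)$, the Gibbs state is unique and $|\Cov(\sigma_0,\sigma_{ne_1})|\le(C_*\delta)^{n/m}$. Under $\mathrm H_2(m,\delta)$, we have $\mm>0$.
\end{lemma}

\begin{proof}
Take $\delta_*$ as in Lemma~\ref{lem:doubling}, with $C_*\delta_*\le1/2$, and let $M=2^jm$. Iterating that lemma gives
\begin{equation}\label{eq:gaps}
\Big|\frac{\lambda_2(M)}{\lambda_1(M)}\Big|^M\le(C_*\delta)^{M/m}\quad\text{if }q=1,\qquad1-\Big|\frac{\lambda_2(M)}{\lambda_1(M)}\Big|^M\le(C_*\delta)^{M/m}\quad\text{if }q=2.
\end{equation}

Let $q=1$. On the infinite cylinder of circumference $M$, the rows form a reversible Markov chain. So two spins at distance $n$ along the axis have covariance at most $(C_*\delta)^{n/m}$ in modulus. A subsequential limit as $j\to\infty$ is a translation-invariant Gibbs state with the same bound. By \cite{GH00}, it equals $\frac12(\mu^{\mathrm N+}+\mu^{\mathrm N-})$. In that state the covariance tends to $\mm^2$ along even distances. Hence $\mm=0$.

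Let $q=2$. Fix $n\ge2$ and take $M>2n$. Use the variables $\widehat\sigma$ on the part of the cylinder between the rows $-n$ and $n$, and define $\Delta$ as in Lemma~\ref{lem:cross} for these two rows. By that lemma, any two rows of the $2n$-step transition matrix have ratio at most $e^{2\Delta}$. Doeblin's bound gives
\begin{equation}\label{eq:doeblin}
1-|\lambda_2(M)/\lambda_1(M)|^{2n}\ge e^{-2\Delta}.
\end{equation}

Let $P^\pm$ be the law of the middle row when both boundary rows equal $\pm$. Reflection in the middle row and Jensen's inequality give
\[\Delta=-2\log\sum_s\sqrt{P^+(s)P^-(s)}\le\sum_sP^+(s)\log\frac{P^+(s)}{P^-(s)}.\]
Both $\log P^+$ and $\log P^-$ are $\Gamma$-Lipschitz for the Hamming distance, where $\Gamma=8\beta+2|h|$. Put
\[d_n:=\mu^{\mathrm N+}_{B_{n-1},\beta,h}[\sigma_0=+1]-\mu^{\mathrm N-}_{B_{n-1},\beta,h}[\sigma_0=+1].\]
By monotonicity, $P^+$ and $P^-$ can be coupled with expected Hamming distance at most $Md_n$. Consequently,
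\[\Delta\le\sum_sP^-(s)\log\frac{P^+(s)}{P^-(s)}+2\Gamma Md_n\le2\Gamma Md_n.\]
Combining this with \eqref{eq:gaps} and \eqref{eq:doeblin}, we obtain $e^{-4\Gamma Md_n}\le2^{-M/m}$. Thus $4\Gamma m\,d_n\ge\log2$ for every $n$, and so $\mm>0$.
\end{proof}

\subsection{Uniqueness on the critical curve}

\begin{proposition}\label{prop:critical}
For every $|h|<\rho_0$, we have $\mm(\bN(h),h)=0$.
\end{proposition}

\begin{proof}
Fix $k$, and take an $\ell_k$-admissible torus with even sides $M$ and $N$. Add the terms $\varepsilon\widehat\sigma_u$ to $U_0(\bN(h),h)$. Denote the resulting interactions by $U_j^\varepsilon$ and the partition function by $Z(\varepsilon)$. By Proposition~\ref{prop:compare}(i), \eqref{eq:nonlinear} and \eqref{eq:crude},
\[\|U^\varepsilon_{j+1}-U^0_{j+1}\|\le L_j^{2-c_1/2}\|U^\varepsilon_j-U^0_j\|\]
as long as $\|U_j^\varepsilon\|\le L_j^{-10}$. Hence there is $\varepsilon_k>0$, independent of the torus, such that for complex $|\varepsilon|<\varepsilon_k$ the interaction $U_k^\varepsilon$ is defined and
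\[\|U_k^\varepsilon-U_k^0\|\le C_0|\varepsilon|\ell_k^{2-c_1/2}.\]
The sum of the exponents extracted in \eqref{eq:identity} during these $k$ steps is analytic and $O(MN)$ on this disc. Its symmetric second difference at $0$ is therefore at most $C_kMN|\varepsilon|^2$. For small real $\varepsilon$, we conclude that
\[\frac1{MN}\log\frac{Z(\varepsilon)Z(-\varepsilon)}{Z(0)^2}\le C_k\varepsilon^2+C_0|\varepsilon|\ell_k^{-c_1/2}.\]
Let $M,N\to\infty$, and then $\varepsilon\to0$. By \eqref{eq:cusp}, $2\mm\le C_0\ell_k^{-c_1/2}$. Since $k$ is arbitrary, $\mm=0$.
\end{proof}

We can now prove the two theorems. The definition of the scales gives
\begin{equation}\label{eq:scales}
1/t_{k+1}\le C_0\ell_k^{1.015},\qquad\text{and hence}\qquad\ell_k^{-7/3}\le C_0t_{k+1}^{2.29}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $\beta=\bN(h)+t$, where $|h|<\rho_0$ and $t\ne0$ is small. Choose $k$ with $t_{k+1}\le|t|<t_k$. Let $m$ be the least even multiple of $\ell_k$ exceeding $K|t|^{-1}\log(1/|t|)$, where $K$ is a large constant, and put $N=m+\ell_k$. Since $1/|t|>10\ell_k$, we have $m\le2K|t|^{-1}\log(1/|t|)$. Also, $N$ is odd and all the tori in Definition~\ref{def:H} are $\ell_k$-admissible.

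On these tori, Proposition~\ref{prop:compare}(ii) and \eqref{eq:scales} give
\[\log Z_{M,N}(\beta,h)=\log Z_{M,N}(\beta_c+\kappa(h)t,0)+MN\sum_{j<k}E_j(t)+O\big(|t|^{0.29}\log^2|t|\big),\]
where $M$ and $N$ now denote the two sides. If $K$ is large, the error in Lemma~\ref{lem:kaufman} at $\beta_c+\kappa(h)t$ is $O(|t|)$. Hence there is $t_*>0$, independent of $h$, such that $\mathrm H_q(m,|t|^{1/4})$ holds for $0<|t|<t_*$. Here $q=1$ if $t<0$, and $q=2$ if $t>0$. After decreasing $t_*$, Lemma~\ref{lem:criterion} proves the theorem for these $\beta$. The decay rate that it gives is $m^{-1}\log(|t|^{-1/4}/C_*)\ge c|t|$. The case $t=0$ is Proposition~\ref{prop:critical}.

Next let $\beta\to\infty$. On a fixed even torus, the two N\'eel configurations dominate and have total magnetization zero. On a torus with an odd side, every configuration has an unsatisfied edge. So there is $\beta_1$ such that $\mathrm H_2(4,\delta_*)$ holds, with $p=2\beta$ and $N=5$, for all $\beta\ge\beta_1$ and $|h|\le1$.

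Finally, consider the compact set of $\beta\in[0,\beta_1]$ with $|\beta-\beta_c|\ge t_*/2$. By Lemma~\ref{lem:kaufman}, there is a single $m$ for which $\mathrm H_q(m,\delta_*/2)$ holds on this set at $h=0$. Here $q=1$ below $\beta_c$ and $q=2$ above it. By uniform continuity, $\mathrm H_q(m,\delta_*)$ holds on the same set for $|h|<h_0$, if $h_0$ is small. We also take $h_0\le\rho_0$ so small that $|\bN(h)-\beta_c|<t_*/2$ for $|h|<h_0$. The three ranges then cover all $\beta\ge0$, and Lemma~\ref{lem:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
Choose $k$ with $t_{k+1}/2\le|t|<t_k/2$. Letting $M,N\to\infty$ in Proposition~\ref{prop:compare}(ii) gives
\[p(\bN(h)+t,h)-p(\beta_c+\kappa(h)t,0)=\sum_{j<k}E_j(t)+O(\ell_k^{-7/3}).\]
The $i$th Taylor coefficient of $E_j$ at $0$ is at most $C_0\ell_j^{-7/3}t_j^{-i}$ in modulus. This bound decreases at least geometrically in $j$ for $i\le2$, and increases at least geometrically for $i=3$. Let $P_h$ be the sum, over all $j$, of the quadratic Taylor polynomials of $E_j$. Then
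\[
\Big|\sum_{j<k}E_j(t)-P_h(t)\Big|\le C_0\sum_{j<k}\ell_j^{-7/3}\Big(\frac{|t|}{t_j}\Big)^3+C_0\sum_{j\ge k}\ell_j^{-7/3}\sum_{i=0}^2\Big(\frac{|t|}{t_j}\Big)^i\le C_0\ell_k^{-7/3}.
\]
By \eqref{eq:scales}, $\ell_k^{-7/3}=O(|t|^{9/4})$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGG23} G.~Antinucci, A.~Giuliani and R.~L. Greenblatt. Energy correlations of non-integrable Ising models: the scaling limit in the cylinder. \emph{Comm. Math. Phys.} 397, 2023.

\bibitem{BW90} H.~W.~J. Bl\"ote and X.-N. Wu. Accurate determination of the critical line of the square Ising antiferromagnet in a field. \emph{J. Phys. A} 23, 1990.

\bibitem{BHW99} G.~R. Brightwell, O.~H\"aggstr\"om and P.~Winkler. Nonmonotonic behavior in hard-core and Widom--Rowlinson models. \emph{J. Stat. Phys.} 94, 1999.

\bibitem{DSS23} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.

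\bibitem{Dob68} R.~L. Dobrushin. The problem of uniqueness of a Gibbsian random field and the problem of phase transitions. \emph{Funct. Anal. Appl.} 2, 1968.

\bibitem{DHN11} H.~Duminil-Copin, C.~Hongler and P.~Nolin. Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model. \emph{Comm. Pure Appl. Math.} 64, 2011.

\bibitem{Fis60} M.~E. Fisher. Lattice statistics in a magnetic field. I. A two-dimensional super-exchange antiferromagnet. \emph{Proc. Roy. Soc. London Ser. A} 254, 1960.

\bibitem{FV18} S.~Friedli and Y.~Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2018.

\bibitem{GH00} H.-O. Georgii and Y.~Higuchi. Percolation and number of phases in the two-dimensional Ising model. \emph{J. Math. Phys.} 41, 2000.

\bibitem{GGM12} A.~Giuliani, R.~L. Greenblatt and V.~Mastropietro. The scaling limit of the energy correlations in non-integrable Ising models. \emph{J. Math. Phys.} 53, 2012.

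\bibitem{Gro26} T.~Grover. Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states. arXiv:2611.07400, 2026.

\bibitem{JL26} J.~Jiang and S.~Lang. Phase transition in the antiferromagnetic Ising model with external field. arXiv:2610.05184, 2026.

\bibitem{Kau49} B.~Kaufman. Crystal statistics. II. Partition function evaluated by spinor analysis. \emph{Phys. Rev.} 76, 1949.

\bibitem{Kau87} M.~Kaufman. Square-lattice Ising model in a weak uniform magnetic field: renormalization-group analysis. \emph{Phys. Rev. B} 36, 1987.

\bibitem{KP86} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.

\bibitem{MW73} B.~M. McCoy and T.~T. Wu. \emph{The Two-Dimensional Ising Model}. Harvard University Press, 1973.

\bibitem{Ons44} L.~Onsager. Crystal statistics. I. A two-dimensional model with an order-disorder transition. \emph{Phys. Rev.} 65, 1944.

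\bibitem{OAI26a} OpenAI. Conformal universality of bulk Ising correlations under weak interactions. Preprint, github.com/openai/math, 2026.

\bibitem{OAI26b} OpenAI. Buffered comparison and stopping-band resolution in critical Ising. Preprint, github.com/openai/math, 2026.

\bibitem{OAI26c} OpenAI. The periodic spin-one Haldane gap. Preprint, github.com/openai/math, 2026.

\bibitem{SML64} T.~D. Schultz, D.~C. Mattis and E.~H. Lieb. Two-dimensional Ising model as a soluble problem of many fermions. \emph{Rev. Modern Phys.} 36, 1964.

\end{thebibliography}

\end{document}
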